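\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoAlph}{Theorem}
\renewcommand{\thetheoAlph}{\Alph{theoAlph}}

\title[Transience of balanced excited random walks]
{Transience and linear range for balanced excited random walks
in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a walk on $\Z^d$ which uses one centred step distribution on its
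first visit to a site and another one on later visits. Both distributions are
finitely supported, and both may be degenerate. If together they span $\R^d$,
with $d\ge3$, and the second is not trivial, we prove that the walk is transient,
that its range grows linearly, and that it escapes at rate $\sqrt n$ up to a power
of $\log n$. In particular the walk $M(2,1)$ is transient. This completes the
solution, begun by Benjamini, Kozma and Schapira \cite{BKS} and continued by
Peres, Schapira and Sousi \cite{PSS}, of the transience problem posed in
\cite{BKS}. We also show that every uniformly elliptic martingale on $\Z^d$,
$d\ge3$, with bounded steps has linear range.
\end{abstract}

\maketitle

\section{Introduction}

The excited random walk of Benjamini and Wilson \cite{BW} receives a drift
whenever it stands on a new site. In the balanced version, introduced by
Benjamini, Kozma and Schapira \cite{BKS}, a new site changes the covariance of
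the next step and not its mean. The walk is then a martingale, but this does not
decide its behaviour: martingales with bounded and uniformly elliptic steps can be
recurrent in any dimension (see \cite{PPS}). If the two step distributions are
degenerate there is a further difficulty. The walk can move in some directions
only from new sites, so its ellipticity depends on the growth of its own range.

Our goal is to settle the question of transience for all such walks in dimension
at least three. The strategy has a loose parallel in the work of Akahori, Collevecchio and
Takei \cite{ACT} on edge-reinforced walks on the half-line. They read the numbers
of edge crossings off the square variation of Davis's martingale \cite{Davis}.
They then either combine this with a second constraint through H\"older's
inequality, or estimate the square variation to obtain transience. In our setting
the square variation is an affine function of the size of the range. The role of
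H\"older's inequality is played by Lemma~\ref{le:convex}, which bounds the number
of first visits to a set by a power of its volume times a power of the square
variation.

Several ingredients have earlier sources. Lemma~\ref{le:convex} is a version
of the Aleksandrov--Bakelman--Pucci estimate, used for balanced walks by Lawler
\cite{Lawler} and by Kuo and Trudinger \cite{KT}. Splitting self-intersections
over dyadic time intervals is a classical device (see \cite{LeGall}). Bounds on
the number of visited sites in a line or a plane are used in \cite{BKS,PSS}, and
our choice of norm comes from \cite{PPS}.

\subsection{Balanced excited random walks}

Let $\mu$ and $\nu$ be probability measures on $\Z^d$. We define
$\X=(X_n)_{n\ge0}$ as follows. Set $X_0=0$ and
\[
R_n:=\{X_0,\dots,X_{n-1}\},\qquad R_0:=\emptyset .
\]
The time $n$ is called \emph{fresh} if $X_n\notin R_n$. Thus $|R_n|$ is the number
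of fresh times in $[0,n)$. Given $\mathcal F_n:=\sigma(X_0,\dots,X_n)$, the step
$X_{n+1}-X_n$ has law $\mu$ if $n$ is fresh, and law $\nu$ otherwise. We call $\X$
the \emph{$(\mu,\nu)$-walk}. It is \emph{transient} if almost surely it visits
every site finitely many times.

The walk $M(d_1,d_2)$ of \cite{BKS} lives in dimension $d=d_1+d_2$. For this walk,
$\mu$ is a simple random walk step in the first $d_1$ coordinates, and $\nu$ is a
simple random walk step in the last $d_2$ coordinates. If $d_1\ge3$ or $d_2\ge3$,
one group of coordinates is a time change of a transient simple random walk. Two
of the other cases have been solved.

\setcounter{theoAlph}{1}
\begin{theoAlph}[\cite{BKS,PSS}]\label{th:B}
The walks $M(2,2)$ and $M(1,2)$ are transient.
\end{theoAlph}

The first case is due to Benjamini, Kozma and Schapira, who also raised the
problem of transience in dimension three. Their proof includes a lower bound of
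order $n/(\log n)^2$ on the range of $M(2,2)$. The second case is due to Peres,
Schapira and Sousi. The known results are collected in the following table.

\begin{center}
{\bf TABLE I}
\vspace{0.3cm}

\begin{tabular}{|c||c|c|c|}\hline
 & $d_2=1$ & $d_2=2$ & $d_2\ge3$\\ \hline\hline
$d_1=1$ & (dimension two) & transient \cite{PSS} & transient\\ \hline
$d_1=2$ & ?? & transient \cite{BKS} & transient\\ \hline
$d_1\ge3$ & transient & transient & transient\\ \hline
\end{tabular}
\end{center}

\medskip
To our knowledge, the case with the question marks has remained open. Camarena,
Panizo and Ram\'irez \cite{CPR} allowed the two groups of coordinates to overlap,
so that $d_1+d_2>d$. They proved transience for $d\ge5$, and in most cases for
$d=4$. We do not treat dimension two, for which we refer to \cite{AHR}.

When neither measure is degenerate, the rule for choosing between them does not
matter.

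\setcounter{theoAlph}{15}
\begin{theoAlph}[Peres, Popov and Sousi \cite{PPS}]\label{th:P}
Let $d\ge3$. Let $\mu$ and $\nu$ be centred and finitely supported, and suppose
that each of the two supports spans $\R^d$. Then every walk which chooses between
$\mu$ and $\nu$ by an adapted rule is transient.
\end{theoAlph}

\section{Main results}

\begin{definition}
The pair $(\mu,\nu)$ is \emph{admissible} if both measures are centred and
finitely supported, $\nu\ne\delta_0$, and the union of the two supports spans
$\R^d$.
\end{definition}

\begin{theorem}\label{th:main}
Let $d\ge3$, let $(\mu,\nu)$ be admissible, and let $\X$ be the $(\mu,\nu)$-walk.
There are constants $c,C,\gamma\in(0,\infty)$ such that the following hold.
\begin{itemize}
\item[1)] For all $N\ge1$, we have $\P(|R_N|\le cN)\le C\exp(-N^c)$. In
particular, $\liminf_N|R_N|/N\ge c$ a.s.
\item[2)] For all $N\ge1$ and $\delta\in(0,1)$,
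\[
\P\Big(\min_{N\le n\le2N}|X_n|\le\delta\sqrt N\Big)\le C(\delta^\gamma+N^{-c}).
\]
\item[3)] Almost surely, $|X_n|\ge\sqrt n\,(\log n)^{-C}$ for all large $n$. In
particular, $\X$ is transient.
\end{itemize}
\end{theorem}

The theorem covers $M(2,1)$ and all the overlapping walks of \cite{CPR} with
$d\ge3$. It also strengthens Theorem~\ref{th:B}, since it gives linear range and a
rate of escape for $M(1,2)$ and $M(2,2)$. The next example shows that it cannot be
extended to arbitrary adapted rules, as in Theorem~\ref{th:P}.

\begin{example}
Take the two measures of $M(2,1)$. Make one step with each of them. Then use $\nu$
until the third coordinate vanishes, and $\mu$ until the first two coordinates
vanish. Repeating this procedure gives a walk which uses both measures infinitely
often, and returns to the origin infinitely often.
\end{example}

A simpler form of the proof of part 1) applies to general martingales. For these,
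the best lower bound on the range that we know of is $N^{1/2+a}$ with some small
$a>0$ (see \cite{MPRV,MP}).

\begin{proposition}\label{pr:mart}
Let $d\ge3$ and let $\X$ be a martingale on $\Z^d$, with respect to any
filtration. Suppose that its steps are bounded by a constant, and that their
conditional covariance matrices are bounded below by a fixed positive multiple of
the identity. Then part 1) of Theorem~\ref{th:main} holds for $\X$.
\end{proposition}

\begin{remark}
By \eqref{eq:cov} and \eqref{eq:old} below, part 1) implies that the variance of
$X_N$ is of order $N$ in every direction. We do not prove that $|R_N|/N$
converges. By the martingale central limit theorem, convergence to a constant
would give a Brownian scaling limit.
\end{remark}

\section{Proof of Theorem~\ref{th:main}}

The constants $c,C\in(0,\infty)$ depend only on $\mu$ and $\nu$, and may change
from line to line. We write $\P_n$ and $\E_n$ for conditioning on $\mathcal F_n$.
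Estimates which hold for $\E_n$ at every $n$ also hold at bounded stopping times.
Let $\ell\ge1$ be a bound on the length of the steps, and let $\Sigma_\mu$ and
$\Sigma_\nu$ be the covariance matrices of $\mu$ and $\nu$.

The process $\X$ is a martingale, and its square variation records the range. If
$p:=\E_n[|R_{n+t}|-|R_n|]$, then the orthogonality of the increments gives
\begin{equation}\label{eq:cov}
\E_n\big[(X_{n+t}-X_n)(X_{n+t}-X_n)^{\top}\big]=p\,\Sigma_\mu+(t-p)\,\Sigma_\nu .
\end{equation}

The second coefficient is easy to bound. Since $\mu$ is centred and is supported
on finitely many integer points, the origin is a rational convex combination of
these points. So there is $b\ge2$ such that some $b-1$ points of the support,
repetitions allowed, add up to zero. If the next $b-1$ steps drawn from $\mu$ are
these points, then the times $n,\dots,n+b-1$ cannot all be fresh. Hence there is
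$c_1\in(0,1)$ such that
\begin{equation}\label{eq:old}
t-p\ge c_1t\qquad\text{for all $n\ge0$ and $t\ge b$}.
\end{equation}
The matrix $\Sigma_*:=\Sigma_\mu+c_1\Sigma_\nu$ is positive definite, by
admissibility. The main task is to bound the first coefficient $p$ from below.

We use two known facts. First, if $(S_s)$ is a centred random walk on a lattice,
with finitely supported steps which span a space of dimension $k$, then
\begin{equation}\label{eq:heat}
\sup_y\P(S_s=y)\le Cs^{-k/2}\qquad\text{for all $s\ge1$}
\end{equation}
(see \cite[Section 7]{Spitzer}). The second fact is the linear algebra behind
Theorem~\ref{th:P}. We recall its short proof in the Appendix.

\begin{lemma}[see \cite{PPS}]\label{le:norm}
Let $d\ge3$. Let $\Sigma_1$ be positive definite, and let $\Sigma_2$ be positive
semidefinite of rank at least two. There are an invertible matrix $Q$ and
$\kappa\ge0$ such that every non-negative linear combination $\Sigma$ of
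$\Sigma_1$ and $\Sigma_2$ satisfies
\[
\tr(Q\Sigma Q^\top)\ge(2+\kappa)\,\lambda_{\max}(Q\Sigma Q^\top).
\]
If $\Sigma_2$ is positive definite, we can take $\kappa>0$.
\end{lemma}

\subsection{Proof of Theorem~\ref{th:main} part 1)}

We show that the walk is seldom close to a part of its range which was created
long ago. The first lemma bounds the number of fresh times spent in a given set.

\begin{lemma}\label{le:convex}
Let $B\subset\Z^d$ be finite and $\mathcal F_n$-measurable. For every integer
$T\ge1$,
\[
\E_n\big[\#\{j\in[n,n+T)\colon j\text{ is fresh},\ X_j\in B\}\big]
\le C\,|B|^{1/d}\sqrt T .
\]
\end{lemma}

\begin{proof}
We may assume that $B\ne\emptyset$. We first construct a convex function with a
corner at each point of $B$, as in semi-discrete optimal transport \cite{AHA}.
Let $\Omega\subset\R^d$ be the centred ball of volume $|B|$. For $a\in\R^B$ set
\[
\psi_a(q):=\max_{y\in B}(q\cdot y-a_y),\qquad
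\Phi(a):=\int_\Omega\psi_a(q)\,{\rm d}q+\sum_{y\in B}a_y .
\]
The function $\Phi$ is continuous, and is unchanged when the same constant is
added to all the $a_y$. On the set $\{\min_ya_y=0\}$ it tends to infinity with
$\sum_ya_y$. So it attains its minimum, at a point $a$ which we now fix. Let
\[
\Omega_x:=\{q\in\Omega\colon\psi_a(q)=q\cdot x-a_x\},\qquad x\in B.
\]
These sets overlap only on hyperplanes, so
$\partial\Phi/\partial a_x=1-{\rm vol}(\Omega_x)$. Hence each $\Omega_x$ has
volume one. Define
\[
u(z):=\sup_{q\in\Omega}\big(q\cdot z-\psi_a(q)\big),\qquad z\in\R^d.
\]
This function is convex, and its Lipschitz constant is at most $C|B|^{1/d}$. For
$x\in B$ we have $u(x)\le a_x$, and therefore
\begin{equation}\label{eq:subgrad}
u(x+h)\ge u(x)+q\cdot h\qquad\text{for all $q\in\Omega_x$ and $h\in\R^d$}.
\end{equation}

By convexity, $(u(X_j))_{j\ge n}$ is a submartingale. Suppose that $j\ge n$ is
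fresh and that $X_j=x\in B$. The increment $h:=X_{j+b}-X_j$ is centred and bounded
by $b\ell$. By \eqref{eq:cov} and \eqref{eq:old}, its conditional covariance is at
least $\Sigma_*$. It follows that $\E_j|v\cdot h|\ge c|v|$ for all $v\in\R^d$. As
$\Omega_x$ has volume one, it contains two points $q,q'$ with $|q-q'|\ge c$. By
\eqref{eq:subgrad},
\[
\E_j[u(X_{j+b})-u(X_j)]\ge\E_j[\max(q\cdot h,q'\cdot h)]
=\tfrac12\,\E_j|(q-q')\cdot h|\ge c.
\]
At every other time the left-hand side is non-negative. We sum over
$j\in[n,n+T)$.The expectation in the lemma is then at most
\[
C\sum_{i=0}^{b-1}\E_n[u(X_{n+T+i})-u(X_{n+i})]
\le C|B|^{1/d}\max_{i<b}\E_n|X_{n+T+i}-X_{n+i}|.
\]
The last expectation is at most $\ell\sqrt T$, by \eqref{eq:cov} and the
Cauchy--Schwarz inequality.
\end{proof}

To pass from fresh times to all times, we need to know that the walk finds a new
site quickly. Let $E\subset\R^d$ be the span of the support of $\nu$, and let
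$m:=\dim E\ge1$. For $x\in\Z^d$, the \emph{disc} of centre $x$ and radius $r$ is
\[
D(x,r):=\{y\in\Z^d\cap(x+E)\colon|y-x|\le r\}.
\]
It has of order $r^m$ points. We show that only a small part of it is visited.

\begin{lemma}\label{le:disc}
For each $\eta\in(0,1)$ there are $r_\eta,C_\eta<\infty$ such that, for every
$n$, every disc $D=D(x,r)$ with $r\ge r_\eta$, and every integer $T\ge r$,
\[
\E_n\big[\#\{j\in[n,n+T)\colon j\text{ is fresh},\ X_j\in D\}\big]
\le C_\eta\,r^{m-1}T^\eta .
\]
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\eta$.

Suppose first that $m=1$. The projection of $\X$ to $\R^d/E$ moves only at fresh
times. Along the successive fresh times it is therefore a centred random walk,
whose steps span a space of dimension $d-1\ge2$. The disc $D$ projects to a single
point. By \eqref{eq:heat}, the expectation is at most $C(1+\log T)$.

Suppose now that $m\ge2$. Apply Lemma~\ref{le:norm} to $\Sigma_*$ and
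$\Sigma_\nu$, and write $\|y\|:=|Qy|$. By \eqref{eq:cov} and \eqref{eq:old}, the
conditional covariance $\Sigma$ of $h:=X_{j+b}-X_j$ is a non-negative combination
of $\Sigma_*$ and $\Sigma_\nu$. Moreover, $\widetilde\Sigma:=Q\Sigma Q^\top$ has
trace at least $c$. Taylor's formula gives, for all $y$ with $\|y\|$ large enough,
\begin{equation}\label{eq:sub}
\E_j\|y+h\|^\eta-\|y\|^\eta
\ge\frac\eta2\|y\|^{\eta-2}
\big(\tr\widetilde\Sigma-(2-\eta)\lambda_{\max}(\widetilde\Sigma)\big)
-C\|y\|^{\eta-3}\ge0,
\end{equation}
because the expression in parentheses is at least
$(\eta/2)\tr\widetilde\Sigma$.

Fix $K$ so that, for all $r\ge1$, the set $U:=\{y\colon\|y-x\|\le Kr\}$ contains
every point within distance $b\ell$ of $D$. Take $r_\eta\ge1$ so large that
\eqref{eq:sub} holds when $\|y\|\ge Kr_\eta$. A \emph{passage} begins when the
walk is in $D$, and ends at the first later time at which $\|X_j-x\|\ge2Kr$. The
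next passage begins at the next visit to $D$.

Let $\sigma$ be the end of a passage. Consider $\|X_{\sigma+kb}-x\|^\eta$ for
$0\le k\le\lceil T/b\rceil$, stopped when $X_{\sigma+kb}\in U$. By
\eqref{eq:sub} this is a submartingale, and it is bounded by $(CT)^\eta$. If
$\theta$ denotes the conditional probability that it is never stopped, then
\[
(2Kr)^\eta\le(Kr)^\eta+\theta\,(CT)^\eta .
\]
Thus $\theta\ge cT^{-\eta}$. If it is never stopped, the walk avoids $D$ during
$[\sigma,\sigma+T]$. So the expected number of passages in $[n,n+T)$ is at most
$CT^\eta$.

It remains to show that the conditional expectation of the number of fresh times
spent in $D$ during one passage is at most $Cr^{m-1}$. If $m\ge3$, we use that
$|X_j-x|^2$ increases in conditional mean by at least $c$ every $b$ steps. The
expected duration of a passage is then at most $Cr^2\le Cr^{m-1}$. If $m=2$, we
choose a non-zero linear form $f$ which vanishes on $E$. By admissibility, $f$
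does not vanish on the whole support of $\mu$. Hence the submartingale
$|f(X_j-x)|$ increases in conditional mean by at least $c$ at each fresh time
spent in $D$. During a passage it is bounded by $Cr$, and optional stopping gives
the claim.
\end{proof}

From now on we fix $\eps:=1/100$.

\begin{definition}
Let $T$ be a positive integer and let $r:=T^\eps$. A subset of $\Z^d$ is
\emph{$T$-sparse} if it has at most $\frac12r^{m-1/2}$ points in each disc of
radius $r$. A time $j$ is \emph{$T$-open} if
$|R_j\cap D(X_j,r)|\le r^{m-1/2}$.
\end{definition}

\begin{lemma}\label{le:open}
For all large $T$, with $r:=T^\eps$, the following hold for every $n$.
\begin{itemize}
\item[(i)] $\P_n(R_{n+T^2}\setminus R_n\text{ is not $T$-sparse})\le\exp(-T^c)$.
\item[(ii)] If $n$ is $T$-open, then
$\P_n(\text{there is a fresh time in }[n,n+r^2])\ge1/2$.
\item[(iii)] If $B\subset\Z^d$ is $\mathcal F_n$-measurable and
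$|B|\le T^{1+\eps}$, then
\[
\E_n\big[\#\{j\in[n,n+T)\colon j\text{ is $T$-open},\ \dist(X_j,B)\le r\}\big]
\le CT^{9/10}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix a disc $D$ of radius $r$, and let $V$ be the number of fresh times in
$[n,n+T^2)$ spent in $D$. We apply Lemma~\ref{le:disc} with $\eta=\eps/10$ and
with $T^2$ in place of $T$. Set $v:=\lceil2C_\eta r^{m-1}T^{\eps/5}\rceil$. By
Markov's inequality, from any stopping time the conditional probability of
counting $v$ further such times is at most $1/2$. Hence
$\P_n(V\ge kv)\le2^{-k}$ for every integer $k\ge1$. As
$r^{m-1/2}=r^{m-1}T^{\eps/2}$, we obtain
\[
\P_n\big(V>\tfrac12r^{m-1/2}\big)\le2\exp(-cT^{3\eps/10}).
\]
The walk can reach at most $CT^{2d}$ discs of radius $r$ in $T^2$ steps, and a
union bound proves (i).

(ii) Let $s:=\lfloor r^2/(4\ell^2)\rfloor$. Let $S$ be a random walk with step law
$\nu$, started at $X_n$, whose steps are used by $\X$ at its non-fresh times from
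time $n$ on. If there is no fresh time in $[n,n+s]$, then $X_{n+s}=S_s$ and this
point belongs to $R_n$. By Chebyshev's inequality and \eqref{eq:heat},
\[
\P_n(S_s\in R_n)\le\frac{s\ell^2}{r^2}+Cs^{-m/2}r^{m-1/2}
\le\frac14+Cr^{-1/2}\le\frac12 .
\]

(iii) Let $B'$ be the set of lattice points within distance $r+\ell r^2$ of $B$,
so that $|B'|\le Cr^{2d}|B|$. By (ii), each time $j$ counted in (iii) is followed,
with conditional probability at least $1/2$, by a fresh time $i\in[j,j+r^2]$.
Necessarily $X_i\in B'$. A given $i$ arises from at most $r^2+1$ values of $j$.
By Lemma~\ref{le:convex}, the expectation in (iii) is at most
\[
Cr^2|B'|^{1/d}\sqrt T\le CT^{4\eps+(1+\eps)/d+1/2}.
\]
Since $d\ge3$, the exponent is smaller than $9/10$.
\end{proof}

We can now bound the first coefficient in \eqref{eq:cov}.

\begin{proposition}\label{pr:key}
There is $c_2>0$ with the following property. Let $W$ be a large enough power of
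two, and let $n\le W^{1+\eps}$. On the event that $R_n$ is $W$-sparse,
\[
\E_n\big[|R_{n+W}|-|R_n|\big]\ge c_2W .
\]
\end{proposition}

\begin{proof}
Let $I:=[n,n+W)$. In this proof a \emph{scale} is a power of two which is at most
$W$. For a scale $T$, divide $I$ into consecutive blocks of length $T$. For
$j\in I$ let $a_T(j)$ be the first time of the block containing $j$, and set
$a_{2W}(j):=n$. Define
\[
B_W(j):=R_n,\qquad
B_T(j):=R_{a_T(j)}\setminus R_{a_{2T}(j)}\quad\text{for $T<W$}.
\]
The set $B_T(j)$ is the same for all $j$ in a block of length $T$, is known at the
beginning of that block, and has at most $T^{1+\eps}$ points. Also,
\begin{equation}\label{eq:union}
R_{a_T(j)}=\bigcup_{T'\ge T}B_{T'}(j),
\end{equation}
where the union is over scales. We say that $T$ is \emph{bad} for $j$ if
$\dist(X_j,B_T(j))\le T^\eps$.

We claim that for every large scale $T$ and every $j\in I$,
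\begin{equation}\label{eq:claim}
\P_n\big(\text{no scale $T'>T$ is bad for $j$, and $j$ is not $T$-open}\big)
\le\exp(-T^c).
\end{equation}
Write $a:=a_{2T}(j)$. Since $j<a+T^2$, Lemma~\ref{le:open}(i) shows that
$R_j\setminus R_a$ is $T$-sparse, outside an event of conditional probability at
most $\exp(-T^c)$. If $T<W$ and no larger scale is bad for $j$, then $R_a$ does
not meet $D(X_j,T^\eps)$, by \eqref{eq:union}. If $T=W$, then $R_a=R_n$ is
$T$-sparse by assumption. In both cases $j$ is $T$-open, which proves
\eqref{eq:claim}.

Now classify the times $j$ according to their \emph{largest} bad scale. Suppose
that this scale is $T$. If $j$ is $T$-open, it is counted by
Lemma~\ref{le:open}(iii), applied to its block of length $T$. Otherwise the event
in \eqref{eq:claim} occurs. Therefore, for every large scale $T$,
\begin{equation}\label{eq:largest}
\E_n\big[\#\{j\in I\colon\text{the largest bad scale for $j$ is $T$}\}\big]
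\le CT^{-1/10}\,W .
\end{equation}
The factors $T^{-1/10}$ are summable over the powers of two. So we can fix a large
power of two $t$, not depending on $W$ or $n$, such that
\[
\sum_{k\ge1}C(2^kt)^{-1/10}+\exp(-t^c)\le\frac12 .
\]
Let $W>t$. We use \eqref{eq:largest} for all scales $T>t$, and \eqref{eq:claim}
for $T=t$. They show that the expected number of $t$-open times in $I$ is at least
$W/2$. Set $r:=t^\eps$, which is a constant. By Lemma~\ref{le:open}(ii), the
expected number of fresh times in $I$ is at least
\[
\frac{W/2-r^2-1}{2(r^2+1)} .
\]
This is at least $c_2W$ when $W$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} part 1)]
It is enough to consider large $N$. Let $W$ be the smallest power of two with
$W^{1+\eps}\ge3N$, and let $k_0:=\lfloor N/W\rfloor$. Then $k_0$ is of order
$N^{\eps/(1+\eps)}$. Let $G_n$ be the event that $R_n$ is $W$-sparse. These events
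decrease with $n$, and Lemma~\ref{le:open}(i) gives
\begin{equation}\label{eq:good}
\P(G_{3N})\ge1-\exp(-W^c).
\end{equation}
The variables $Z_k:=(|R_{(k+1)W}|-|R_{kW}|)/W$ take values in $[0,1]$. By
Proposition~\ref{pr:key}, on $G_{3N}$ we have $\E_{kW}[Z_k]\ge c_2$ for all
$k<k_0$. Azuma's inequality, applied to $\sum_{k<k_0}(Z_k-\E_{kW}[Z_k])$, yields
\[
\P\big(|R_N|\le c_2k_0W/2\big)\le\exp(-ck_0)+\exp(-W^c).
\]
This is the required estimate. The almost sure statement follows from the
Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main} part 2)}

We keep $N$, $W$, $k_0$ and $G_n$ as above, and observe the walk at the multiples
of $W$. Let $n=kW\le3N$ and $h:=X_{n+W}-X_n$. By \eqref{eq:cov}, \eqref{eq:old}
and Proposition~\ref{pr:key}, on $G_n$ the conditional covariance of $h$ is
\[
\Sigma=W\big(q\Sigma_\mu+(1-q)\Sigma_\nu\big)
\qquad\text{for some $q\in[c_2,1-c_1]$}.
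\]
The matrices $q\Sigma_\mu+(1-q)\Sigma_\nu$ at the two ends of this interval are
positive definite. Apply Lemma~\ref{le:norm} to them, obtaining $Q$ and
$\kappa>0$. Write $\|y\|:=|Qy|$ and $\widetilde\Sigma:=Q\Sigma Q^\top$. Set
$\gamma:=\min(\kappa/2,1)$, and for a constant $A\ge1$ to be chosen, define
\[
\rho(y):=(\|y\|^2+AW)^{1/2},\qquad\varphi(y):=\rho(y)^{-\gamma}.
\]

We expand $\varphi(y+h)$ around $y=X_n$, and abbreviate $\rho:=\rho(y)$. The
constants in this expansion do not depend on $A$. The first order term is centred.
On $G_n$, the conditional mean of the second order term is at most
\begin{equation}\label{eq:second}
-\frac\gamma2\,\rho^{-\gamma-2}
\big(\tr\widetilde\Sigma-(2+\gamma)\lambda_{\max}(\widetilde\Sigma)\big)
\le-cW\rho^{-\gamma-2}.
\end{equation}
The absolute value of the remainder is at most
\[
C\rho^{-\gamma-3}\|h\|^3+W^{-\gamma/2}\mathbf 1_{\{\|h\|>\rho/2\}} .
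\]
Indeed, if $\|h\|\le\rho/2$, the third derivatives of $\varphi$ between $y$ and
$y+h$ are bounded by $C\rho^{-\gamma-3}$. Otherwise the first term bounds the
Taylor polynomial, and the second bounds $\varphi(y+h)$.

Azuma's inequality gives $\E_n\|h\|^4\le CW^2$. Since $\gamma\le1$ and
$\rho^2\ge AW$, the conditional mean of the remainder is at most
\[
CW^{3/2}\rho^{-\gamma-3}+CW^{2-\gamma/2}\rho^{-4}
\le CA^{-1/2}\,W\rho^{-\gamma-2}.
\]
We fix $A$ so large that this cancels at most half of the right-hand side of
\eqref{eq:second}. Let $U_k:=\varphi(X_{kW})\mathbf 1_{G_{kW}}$. As the events
$G_n$ decrease, we have proved that
\begin{equation}\label{eq:super}
\E_{kW}[U_{k+1}]\le U_k-cW\,U_k^{1+2/\gamma}\qquad\text{whenever $kW\le3N$}.
\end{equation}

In particular $(U_k)$ is a non-negative supermartingale in this range. By Jensen's
inequality, $u_k:=\E[U_k]$ satisfies $u_{k+1}\le u_k(1-cWu_k^{2/\gamma})$. This
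implies $u_{k+1}^{-2/\gamma}\ge u_k^{-2/\gamma}+cW$, and hence
$u_{k_0}\le CN^{-\gamma/2}$. The maximal inequality for non-negative
supermartingales now gives, for every $s>0$,
\[
\P\Big(G_{3N}\cap\Big\{\min_{k_0\le k\le2N/W}|X_{kW}|\le s\Big\}\Big)
\le C\Big(\frac{s^2+W}{N}\Big)^{\gamma/2}.
\]
By Azuma's inequality, outside an event of probability
$CN\exp(-c(\log N)^2)$ we have
\[
|X_n-X_{W\lfloor n/W\rfloor}|\le\sqrt W\log N\qquad\text{for all $n\le2N$}.
\]
Take $s:=\delta\sqrt N+\sqrt W\log N$. Since $W/N\le CN^{-\eps/(1+\eps)}$, the
last two displays and \eqref{eq:good} prove part 2). \qed

\subsection{Proof of Theorem~\ref{th:main} part 3)}

Apply part 2) with $N=2^k$ and $\delta=k^{-2/\gamma}$, for $k\ge2$. The resulting
probabilities are summable. By the Borel--Cantelli lemma, almost surely for all
large $k$,
\[
|X_n|>2^{k/2}k^{-2/\gamma}\qquad\text{for all $n\in[2^k,2^{k+1}]$}.
\]
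This proves part 3) with any $C>2/\gamma$. \qed

\subsection{Proof of Proposition~\ref{pr:mart}}

Here the constants depend on $d$ and on the two bounds in the statement. Every
single step is elliptic. So the proof of Lemma~\ref{le:convex}, with $b=1$, bounds
the expected number of \emph{all} times $j\in[n,n+T)$ with $X_j\in B$ by
$C|B|^{1/d}\sqrt T$.

Let $W$ be a power of two, let $n\le W^{1+\eps}$, and use the notation of the
proof of Proposition~\ref{pr:key}. For each scale $T$,
\[
\E_n\big[\#\{j\in I\colon X_j\in B_T(j)\}\big]
\le CT^{(1+\eps)/d-1/2}\,W\le CT^{-1/10}\,W .
\]
By \eqref{eq:union}, there is a fixed power of two $t$ such that, for $W\ge t$,
the expected number of $j\in I$ with $X_j\notin R_{a_t(j)}$ is at least $W/2$. For
every such $j$, the block of length $t$ which contains $j$ also contains a fresh
time. Hence
\[
\E_n\big[|R_{n+W}|-|R_n|\big]\ge\frac W{2t}.
\]
We conclude by Azuma's inequality, as in the proof of part 1). \qed

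\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{le:norm}]
Choose an invertible matrix $Q_0$ such that $Q_0\Sigma_1Q_0^\top$ is the identity
and $Q_0\Sigma_2Q_0^\top$ is diagonal, with entries
$a_1\ge a_2\ge\dots\ge a_d\ge0$. By assumption $a_2>0$. Let $Q$ be obtained from
$Q_0$ by multiplying its first row by $\sqrt{a_2/a_1}$. Then
\[
Q\Sigma_1Q^\top={\rm diag}(a_2/a_1,1,\dots,1),\qquad
Q\Sigma_2Q^\top={\rm diag}(a_2,a_2,a_3,\dots,a_d).
\]
Since $d\ge3$, both matrices satisfy the required inequality with
$\kappa:=\min(a_2/a_1,a_3/a_2)$. The inequality passes to non-negative
combinations, because the trace is linear and $\lambda_{\max}$ is subadditive.
\end{proof}

\end{document}
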